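\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\nA}{\nabla_{\!A}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1 -- #2}.}

\begin{document}

\title{Steiner symmetrization and ground states\\ for constant magnetic fields in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the lowest Dirichlet eigenvalue of the planar Laplacian with a constant magnetic field of arbitrary intensity. We prove that it does not increase under Steiner symmetrization. It follows that the equilateral triangle and the square are the unique minimizers among triangles and among quadrilaterals of given area or perimeter. This settles a conjecture of D.~Krej\v ci\v r\'ik on rectangles. We also prove that on a bounded simply connected domain the eigenvalue is simple and the ground state has no zeros. The method consists in optimizing the magnetic kinetic energy over the phase of the wave function. This produces a cooperative system for two positive functions, which takes the place of the missing maximum principle.
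\end{abstract}

\noindent\emph{Keywords:} magnetic Laplacian; Steiner symmetrization; P\'olya-Szeg\H o inequality; polygons; Perron-Frobenius property; Aharonov-Bohm fluxes; cooperative systems.

\section{Introduction and main results}

Much of what is known about the dependence of a lowest eigenvalue on the shape of the domain rests on one fact: the ground state can be chosen positive. Positivity makes the eigenvalue simple, allows one to compare the ground state with its mirror images, and gives access to rearrangements. A model result is that the first Dirichlet eigenvalue of the Laplacian does not increase under Steiner symmetrization. From it, G.~P\'olya and G.~Szeg\H o~\cite{PS} deduced that the equilateral triangle and the square have the lowest eigenvalue among triangles and among quadrilaterals of given area.

A magnetic field removes this starting point. The wave function is complex valued, and replacing it by its modulus erases the field. In the presence of holes or of an electric potential, the ground state can indeed vanish and be degenerate~\cite{HHOO,LO}. For a constant field in the plane, the main positive result is the theorem of L.~Erd\H os~\cite{Erdos}: the disk minimizes the lowest eigenvalue at fixed area. His argument has been made quantitative in~\cite{GJM} and was recently applied to a non-linear problem in~\cite{WZ}. It works with the circulation of the current along closed level lines and ends with a radial function, so it does not apply when the expected optimizer is not a disk.

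Polygons are the first test beyond the disk. Sharp \emph{upper} bounds for triangles and parallelograms were obtained in~\cite{LLR}. Lower bounds are harder, even for rectangles, because the variables do not separate. D.~Krej\v ci\v r\'ik~\cite{K} conjectured that the square minimizes the lowest eigenvalue among rectangles of given area or of given perimeter. He proved this for weak fields and related the general case to the simplicity of the eigenvalue. Simplicity holds for weak fields by perturbation, and for strong fields if the torsion function of the domain has a unique non-degenerate maximum~\cite{BLRS}. We know of no earlier result on either question that covers all intensities.

\medskip In this paper we answer both questions, the first one as a consequence of a general symmetrization inequality. Points of $\R^2$ are written $z=(x,y)$, and $z^\perp=(-y,x)$. Let $B\in\R$, let $\Omega\subset\R^2$ be open and non-empty, and let $A$ be a smooth vector field on $\Omega$ with $\curl A=\partial_1A_2-\partial_2A_1=B$. We define
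\[
\lambda(\Omega,A):=\inf_{v\in C_c^\infty(\Omega)\setminus\{0\}}\frac{\int_\Omega|\nA v|^2}{\int_\Omega|v|^2}\,,\qquad\nA:=\nabla-i\,A\,,
\]
and we write $\lambda_B(\Omega):=\lambda(\Omega,A_0)$ with $A_0(z)=\frac B2\,z^\perp$. The quantity $\lambda_B$ is invariant under Euclidean motions and non-increasing under inclusion.

Our first step resembles the elimination of the phase used by D.~Bonheure, J.~Dolbeault, M.J.~Esteban, A.~Laptev and M.~Loss~\cite{BDELL} for Aharonov-Bohm fields, after~\cite{DELL}. They write $\psi=u\,e^{iS}$ and minimize the energy with respect to $S$ on each circle. The angular current is then constant, and the constant is determined by $u$. On a general domain, the optimal phase solves $\operatorname{div}\big(u^2\,(\nabla S-A)\big)=0$, and the constant is replaced by a stream function $\eta$. If we also optimize over the Aharonov-Bohm fluxes through the holes, then $\eta$ vanishes on the whole boundary. Our main observation is that the two functions $h_\pm=\frac12\,(u^2\mp\eta)$ solve
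\begin{equation}\label{System}
-\,\Delta h_\pm+\frac{|\nabla h_\pm|^2}{h_++h_-}=(\Lambda\mp B)\,(h_++h_-)\,,
\end{equation}
where $\Lambda\ge|B|$ is the optimal energy. The vector potential has disappeared. The system is cooperative, homogeneous of degree one and invariant under reflections. We shall prove that $h_\pm>0$, so that the pair $(h_+,h_-)$ can play the role of a positive ground state.

\medskip The Steiner symmetrization of $\Omega$ is the open set
\[
\Omega^\#:=\big\{(x,y)\,:\,2\,|x|<|\Omega^y|\big\}\,,\qquad\Omega^y:=\{x\,:\,(x,y)\in\Omega\}\,.
\]
To discuss equality, we consider domains of the form
\begin{equation}\label{Graph}
\Omega=\big\{(x,y)\,:\,y_-<y<y_+\,,\ |x-m(y)|<\ell(y)\big\}\,,
\end{equation}
where $m$ and $\ell$ are continuous on $[y_-,y_+]$, smooth outside a finite set, and $\ell>0$ on $(y_-,y_+)$. Every convex polygon has this form, in every orientation.

\begin{theorem}[A magnetic P\'olya-Szeg\H o principle]\label{Thm:Steiner}
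For any $B\in\R$, any non-empty open set $\Omega\subset\R^2$ and any smooth $A$ on $\Omega$ with $\curl A=B$, we have
\[
\lambda(\Omega,A)\ge\lambda_B(\Omega^\#)\,.
\]
If $\Omega$ is given by~\eqref{Graph}, the inequality is strict unless $m$ is constant.
\end{theorem}

There is no restriction on the intensity of the field, on the topology of $\Omega$, or on the fluxes through its holes. The conjecture of~\cite{K} is a special case of the next statement.

\begin{corollary}[Triangles and quadrilaterals]\label{Cor:Polygons}
Let $B\in\R$. Among triangles of given area, $\lambda_B$ is minimized by the equilateral triangle and by no other. Among quadrilaterals of given area, convex or not, $\lambda_B$ is minimized by the square and by no other. Both statements also hold with the perimeter fixed instead of the area.
\end{corollary}

Our second theorem describes the ground state itself. Let $\sigma_t(x,y):=(2\,t-x,y)$. We say that $\Omega$ is \emph{$t$-polarized} if $\sigma_t\big(\Omega\cap\{x>t\}\big)\subset\Omega$.

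\begin{theorem}[A magnetic Perron-Frobenius property]\label{Thm:PF}
Let $B\in\R$ and let $\Omega$ be a bounded simply connected domain. Then $\lambda_B(\Omega)$ is a simple eigenvalue, and the ground state $\psi$ has no zeros in $\Omega$. If $\Omega$ is $t$-polarized, then $|\psi|\le|\psi|\circ\sigma_t$ in $\Omega\cap\{x>t\}$.
\end{theorem}

No regularity of the boundary is assumed. If $\Omega=\Omega^\#$, the last assertion shows that $|\psi|$ is even in $x$ and non-increasing in $|x|$.

Several tools used below are classical. The factorization of the magnetic Laplacian by Cauchy-Riemann operators is central in~\cite{Erdos}, stream functions of the current are standard in superconductivity~\cite{SS}, and Lemma~\ref{Lem:Kinetic} starts from a ground state representation of the type found in~\cite{LO}. Reflection arguments for cooperative systems go back to~\cite{Troy}. Reflections are combined with Hadamard's formula, without magnetic field, in~\cite{HKK,FV}. The deformation that leads from a domain to its symmetrization is the partial Steiner symmetrization of~\cite{McNabb,Solynin}.

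Section~\ref{Sec:Prelim} is devoted to the optimization over the phase. Theorem~\ref{Thm:PF} is proved in Section~\ref{Sec:Positivity}, Theorem~\ref{Thm:Steiner} in Section~\ref{Sec:Steiner}, and Corollary~\ref{Cor:Polygons} in Section~\ref{Sec:Polygons}. Three technical points on perturbations of the domain are collected in Appendix~\ref{Sec:Appendix}.

\section{Preliminary results}\label{Sec:Prelim}

\subsection{Gauge and Aharonov-Bohm fluxes}

By complex conjugation, we may and shall assume that $B\ge0$. For an open set $\Omega$, let
\[
\Lambda(\Omega):=\inf\big\{\lambda(\Omega,A)\,:\,A\in C^\infty(\Omega,\R^2)\,,\ \curl A=B\big\}\,.
\]
This is the infimum of $\Lambda$ over the connected components of $\Omega$. If they are all simply connected, then $\Lambda(\Omega)=\lambda_B(\Omega)$ by gauge invariance. With $D_k=\partial_k-i\,A_k$, $D_\pm=D_1\pm i\,D_2$ and $\Delta_A=D_1^2+D_2^2$, we have $[D_1,D_2]=-\,i\,B$ and therefore
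\begin{equation}\label{Factor}
D_\mp D_\pm=\Delta_A\pm B\,.
\end{equation}
Thus $\int|\nA v|^2=\int|D_+v|^2+B\int|v|^2$ for $v\in C_c^\infty(\Omega)$, so that $\Lambda(\Omega)\ge B$.

We call a domain \emph{admissible} if it is bounded and its complement has finitely many components, each with non-empty interior. The bounded components of the complement are the \emph{holes}. Bounded smooth domains and bounded simply connected domains are admissible. A \emph{set of poles} is a finite family of points $a_1,\dots,a_N\notin\overline\Omega$ with at least one point in each hole. Every $A$ with $\curl A=B$ is gauge equivalent in $\Omega$ to
\[
A_\alpha:=A_0+\sum_k\alpha_k\,X_{a_k}\quad\mbox{for some }\alpha\in[0,1]^N\,,\qquad X_a(z):=\frac{(z-a)^\perp}{|z-a|^2}\,.
\]
These fields are smooth near $\overline\Omega$. By Rellich's theorem there is a \emph{minimizer}, by which we mean a pair $(\psi,A)$ with $A=A_\alpha$, $\psi\in H^1_0(\Omega)$, $\|\psi\|_2=1$ and $\int_\Omega|\nA\psi|^2=\Lambda:=\Lambda(\Omega)$.

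The function $\psi$ solves $-\Delta_A\psi=\Lambda\,\psi$. It is real analytic in $\Omega$ and smooth up to any smooth arc of $\partial\Omega$. By Kato's inequality, $-\Delta|\psi|\le\Lambda\,|\psi|$. Hence $|\psi|$ is bounded, and it is dominated by a multiple of the torsion function. Every boundary point lies on a non-degenerate continuum of the complement, so it is regular for the Dirichlet problem, and $\psi$ tends to $0$ at $\partial\Omega$.

\subsection{Optimization over the phase}

To a minimizer on an admissible domain we associate
\begin{equation}\label{Def:eta}
\rho:=|\psi|^2\,,\quad j:=\operatorname{Im}\big(\overline\psi\,\nA\psi\big)\,,\quad\eta(z):=-\frac1\pi\int_\Omega j\cdot X_z\,,\quad h_\pm:=\frac{\rho\mp\eta}2\,.
\end{equation}
The first lemma is the two-dimensional counterpart of the optimization over the phase in~\cite[Lemma~1]{BDELL}.

\begin{lemma}\label{Lem:Stream}
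The function $\eta$ is smooth in $\Omega$ and $\nabla\eta=2\,(j_2,-j_1)$. If $\Omega$ is smooth, then $\eta\in C^\infty(\overline\Omega)$ and $\eta=0$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
Extend $j$ by $0$ outside $\Omega$. Replacing $\psi$ by $e^{i\eps\chi}\psi$ with $\chi\in C^\infty(\R^2,\R)$ and differentiating the energy, we find that $\operatorname{div}j=0$ in the sense of distributions on $\R^2$. Hence there is a compactly supported $\tilde\eta\in W^{1,1}(\R^2)$ with $\nabla\tilde\eta=2\,(j_2,-j_1)$. For $z\notin\partial\Omega$,
\[
\int j\cdot X_z=\frac12\int\nabla\tilde\eta\cdot\nabla\log|\cdot-\,z|=-\,\pi\,\tilde\eta(z)\,,
\]
so $\t\eta=\eta$. The derivative of the energy with respect to $\alpha_k$ is $-2\int j\cdot X_{a_k}=2\pi\,\eta(a_k)$, and it vanishes by minimality. If $\Omega$ is smooth, then $\eta$ is Lipschitz on $\R^2$ and constant on each component of the complement of $\Omega$. All these constants are therefore $0$.
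\end{proof}

\begin{lemma}\label{Lem:System}
In $\Omega$ we have
\[
|\nabla h_\pm|^2=\rho\,|D_\pm\psi|^2\,,\qquad\Delta h_\pm=|D_\pm\psi|^2-(\Lambda\mp B)\,\rho\,.
\]
In particular,~\eqref{System} holds wherever $\psi\ne0$.
\end{lemma}

\begin{proof}
Since $\overline\psi\,D_k\psi=\frac12\,\partial_k\rho+i\,j_k$, Lemma~\ref{Lem:Stream} gives
\[
\overline\psi\,D_\pm\psi=(\partial_1\pm i\,\partial_2)\,h_\pm\,.
\]
Taking moduli yields the first identity. Applying $\partial_1\mp i\,\partial_2$ yields $\Delta h_\pm=|D_\pm\psi|^2+\overline\psi\,D_\mp D_\pm\psi$, and we conclude with~\eqref{Factor}.
\end{proof}

\subsection{Positive minimizers and the magnetic kinetic energy}

We call a minimizer \emph{positive} if $\eta\ge0$ and $h_+>0$ in $\Omega$. In that case $h_-\ge h_+>0$ and $\rho\ge2\,h_+>0$. We denote by $d$ the distance to $\R^2\setminus\Omega$ and by $\nu$ the outer unit normal.

\begin{lemma}\label{Lem:Positive}
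Let $(\psi,A)$ be a minimizer on an admissible domain $\Omega$.
\begin{enumerate}
\item[(i)] If it is positive, then $\sqrt{h_+}$ is superharmonic. Near any point where $\partial\Omega$ is smooth we have $h_+\ge c\,d^2$ with $c>0$, and $\partial_\nu\psi\ne0$ at that point.
\item[(ii)] Assume that $(\eta,h_+)$ is a locally uniform limit of the corresponding pairs for positive minimizers. These may belong to other values of $B$, or to domains that exhaust $\Omega$. Then $(\psi,A)$ is positive.
\item[(iii)] If $\Omega$ is smooth, $B>0$ and $\psi$ has no zeros in $\Omega$, then $\eta\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{System}, and because $\rho\ge2\,h_+$ and $\Lambda\ge B$,
\[
2\,\sqrt{h_+}\;\Delta\sqrt{h_+}=|\nabla h_+|^2\Big(\frac1\rho-\frac1{2\,h_+}\Big)-(\Lambda-B)\,\rho\le0\,.
\]
The lower bound is Hopf's lemma for $\sqrt{h_+}$. It implies that $|\psi|^2\ge2\,c\,d^2$.

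(ii) In the limit, $\eta\ge0$, $h_+\ge0$, and $\sqrt{h_+}$ is superharmonic. Thus either $h_+>0$ in $\Omega$ or $h_+\equiv0$. In the second case $D_+\psi=0$ in $\Omega$ by Lemma~\ref{Lem:System}. The extension of $\psi$ by $0$ then solves this elliptic equation with analytic coefficients in $\R^2\setminus\{a_1,\dots,a_N\}$, and has compact support. Hence $\psi\equiv0$, which is absurd.

(iii) Subtracting the two equations in~\eqref{System} gives $\Delta\eta=\rho^{-1}\,\nabla\rho\cdot\nabla\eta-2\,B\,\rho$. So $\Delta\eta<0$ at any critical point, and $\eta$ has no interior minimum. We conclude with Lemma~\ref{Lem:Stream}.
\end{proof}

\begin{lemma}\label{Lem:Kinetic}
Let $(\psi,A)$ be a positive minimizer on $\Omega$. Let $\omega\subset\Omega$ be open, let $A'$ be smooth on $\omega$ with $\curl A'=B$, and set $X=A'-A$. For all $v\in C_c^\infty(\omega)$,
\begin{equation}\label{Kinetic}
\int_\omega\Big(|\nabla_{\!A'}v|^2-\Lambda\,|v|^2\Big)\ge2\int_\omega h_+\,\big|\nabla_{\!X}(v/\psi)\big|^2\,.
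\end{equation}
As a consequence, $\Lambda(\omega)\ge\Lambda(\Omega)$, and all minimizers on $\Omega$ have the same $\rho$ and the same $\eta$.
\end{lemma}

\begin{proof}
Let $\phi=v/\psi$ and $k=\operatorname{Im}(\overline\phi\,\nabla_{\!X}\phi)$. From $\nabla_{\!A'}v=\phi\,\nA\psi+\psi\,\nabla_{\!X}\phi$ and $\frac12\,\Delta\rho=|\nA\psi|^2-\Lambda\,\rho$ we get
\[
|\nabla_{\!A'}v|^2-\Lambda\,|v|^2=\rho\,|\nabla_{\!X}\phi|^2+2\,j\cdot k+\tfrac12\operatorname{div}\big(|\phi|^2\,\nabla\rho\big)\,.
\]
By Lemma~\ref{Lem:Stream}, $\int2\,j\cdot k=-\int\eta\,\curl k$. Since $\curl X=0$,
\[
\curl k=2\operatorname{Im}\Big(\overline{(\partial_1-i\,X_1)\phi}\;(\partial_2-i\,X_2)\phi\Big)\le|\nabla_{\!X}\phi|^2\,.
\]
As $\eta\ge0$ and $\rho-\eta=2\,h_+$, this proves~\eqref{Kinetic}, and with it $\Lambda(\omega)\ge\Lambda(\Omega)$.

If $(v,A')$ is another minimizer, we approximate $v$ in $H^1_0(\Omega)$ and deduce from~\eqref{Kinetic} that $\nabla_{\!X}\phi=0$. Then $|\phi|\equiv1$ and $\nabla_{\!A'}v=\phi\,\nA\psi$. So the two minimizers have the same $\rho$ and $j$, hence the same $\eta$.
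\end{proof}

\subsection{Exhaustion by smooth domains}

\begin{lemma}\label{Lem:Exhaustion}
An admissible domain $\Omega$ is the increasing union of smooth domains $\omega_n\Subset\Omega$ such that every set of poles for $\Omega$ is a set of poles for $\omega_n$. If $\Omega$ is $t$-polarized, we can also require that
\begin{equation}\label{StrictPol}
\sigma_t\big(\overline{\omega_n}\cap\{x>t\}\big)\subset\omega_n\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $\Omega$ with singularity at $z_0$, extended by $0$. It is continuous and subharmonic in $\R^2\setminus\{z_0\}$. Take $\omega_n=\{G>c_n\}$, where $c_n\searrow0$ are regular values. By the maximum principle, $\omega_n$ is connected and none of its holes is contained in $\Omega$. So each hole of $\omega_n$ contains a hole of $\Omega$.

Assume that $\Omega$ is $t$-polarized. Then $\Omega_-=\Omega\cap\{x<t\}$ is connected, because a path in $\Omega$ can be folded into $\{x\le t\}$ and then pushed slightly to the left. Choose $z_0\in\Omega_-$. The function $G-G\circ\sigma_t$ is superharmonic in $\Omega_-$, vanishes on $\partial\Omega_-$ and is infinite at $z_0$. Hence it is positive in $\Omega_-$, which gives~\eqref{StrictPol}.
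\end{proof}

\section{Proofs}

\subsection{Positivity and reflections}\label{Sec:Positivity}

We prove a version of Theorem~\ref{Thm:PF} that allows for holes.

\begin{proposition}\label{Prop:Main}
On an admissible domain $\Omega$, every minimizer is positive. If $\Omega$ is $t$-polarized, then $h_\pm\le h_\pm\circ\sigma_t$ in $\Omega\cap\{x>t\}$, that is,
\begin{equation}\label{Reflection}
|\eta\circ\sigma_t-\eta|\le\rho\circ\sigma_t-\rho\quad\mbox{in }\Omega\cap\{x>t\}\,.
\end{equation}
\end{proposition}

The proof has three steps.

\step{1}{Positivity on smooth domains} Let $\Omega$ be smooth. We let $B$ vary, and we denote by $\mathcal T$ the set of $B\ge0$ for which there is a positive minimizer. By Lemma~\ref{Lem:Kinetic}, all minimizers are positive if $B\in\mathcal T$. We have $0\in\mathcal T$: by the diamagnetic inequality, the positive Dirichlet eigenfunction together with $A=0$ is a minimizer, and it has $\eta=0$.

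Let $B_n\to B$ and let $(\psi_n,A_{\alpha_n})$ be minimizers for $B_n$. The energy $\Lambda$ is continuous in $B$. By elliptic regularity, along a subsequence $\alpha_n$ converges, $\psi_n$ converges in $C^3(\overline\Omega)$, and the limit is a minimizer for $B$. By Lemma~\ref{Lem:Stream}, $\rho_n$, $\eta_n$ and $h_{\pm,n}$ converge in $C^2(\overline\Omega)$. Lemma~\ref{Lem:Positive}~(ii) then shows that $\mathcal T$ is closed.

Assume now that $B\in\mathcal T$ and that $B_n\notin\mathcal T$, so that $B_n>0$. By Lemma~\ref{Lem:Positive}~(i), $h_\pm\ge c\,d^2$ in $\Omega$. By Lemmas~\ref{Lem:Stream} and~\ref{Lem:System}, the functions $h_{\pm,n}$ and $h_\pm$ vanish on $\partial\Omega$ together with their gradients. The convergence in $C^2(\overline\Omega)$ thus gives $|h_{\pm,n}-h_\pm|\le o(1)\,d^2$. For $n$ large we obtain $h_{\pm,n}>0$, hence $\rho_n>0$, and then $\eta_n\ge0$ by Lemma~\ref{Lem:Positive}~(iii). This is a contradiction. So $\mathcal T$ is also open in $[0,+\infty)$, and $\mathcal T=[0,+\infty)$.

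\step{2}{Reflection on smooth domains} Let $\Omega$ be smooth, write $\sigma=\sigma_t$ and $\Omega_+=\Omega\cap\{x>t\}$, and assume that $\sigma(\overline\Omega\cap\{x>t\})\subset\Omega$. We first note that $d(z)\le d(\sigma z)$ for $z\in\Omega_+$. Indeed, let $q\notin\Omega$ be a nearest point to $\sigma z$. If $q\in\{x\le t\}$, then $\sigma q\notin\Omega$ and $|z-\sigma q|=|\sigma z-q|$. Otherwise $|z-q|\le|\sigma z-q|$.

By Step~1, the functions $h_\pm/d^2$ extend to positive continuous functions on $\overline\Omega$. Hence the ratios $h_\pm/(h_\pm\circ\sigma)$ have upper limit at most $1$ at the points of $\partial\Omega_+\cap\{x=t\}$. They tend to $0$ on the rest of $\partial\Omega_+$. Suppose that
\[
M:=\max_\pm\,\sup_{\Omega_+}\frac{h_\pm}{h_\pm\circ\sigma}>1\,.
\]
Then $M$ is attained at a point of $\Omega_+$, for one of the two signs. The pair $H_\pm:=M\,h_\pm\circ\sigma$ also solves~\eqref{System}. It satisfies $H_\pm\ge h_\pm$, so that $R:=H_++H_-\ge\rho$. Subtracting the equations, we find that
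\[
-\,\Delta(H_\pm-h_\pm)+\frac{\nabla(H_\pm+h_\pm)}R\cdot\nabla(H_\pm-h_\pm)=(R-\rho)\Big(\Lambda\mp B+\frac{|\nabla h_\pm|^2}{R\,\rho}\Big)\ge0\,.
\]
By the strong maximum principle, the ratio that attains $M$ is equal to $M$ on a whole component of $\Omega_+$. This contradicts its boundary behaviour. Therefore $M\le1$.

\step{3}{Admissible domains} Let $\omega_n$ be given by Lemma~\ref{Lem:Exhaustion}. The same fields $A_\alpha$ serve for $\omega_n$ and for $\Omega$, so $\Lambda(\omega_n)\ge\Lambda(\Omega)$. Moreover $\Lambda(\omega_n)\to\Lambda(\Omega)$, since every compact subset of $\Omega$ is eventually contained in $\omega_n$.

Let $(\psi_n,A_{\alpha_n})$ be minimizers on $\omega_n$. Along a subsequence, $\alpha_n$ converges and $\psi_n$ converges weakly in $H^1_0(\Omega)$, strongly in $L^2(\Omega)$ and in $C^\infty_{\rm loc}(\Omega)$. The limit is a minimizer on $\Omega$. The currents converge weakly in $L^1(\Omega)$ and locally uniformly. By~\eqref{Def:eta}, $\eta_n\to\eta$ pointwise, and the convergence is locally uniform by Lemma~\ref{Lem:Stream}. By Step~1 and Lemma~\ref{Lem:Positive}~(ii), the limit is positive. If $\Omega$ is $t$-polarized, it satisfies~\eqref{Reflection} by Step~2. Lemma~\ref{Lem:Kinetic} extends both properties to all minimizers. This proves Proposition~\ref{Prop:Main}.\qed

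\medskip If $\Omega$ is simply connected, no pole is needed and the minimizers are the normalized ground states for $A_0$. Inequality~\eqref{Kinetic} with $X=0$ shows that the quotient of two ground states is constant. Theorem~\ref{Thm:PF} follows.\qed

\subsection{Steiner symmetrization}\label{Sec:Steiner}

We now prove Theorem~\ref{Thm:Steiner}, in four steps.

\step{1}{A deformation of unions of rectangles} Fix $y_0<\dots<y_p$. For each $k$, let $I^k$ be a finite, possibly empty, union of disjoint compact intervals of positive length. Set
\[
K=\bigcup_{k=1}^pI^k\times[y_{k-1},y_k]\,,\qquad U=\operatorname{int}K\,.
\]
We call $U\ne\emptyset$ a \emph{staircase}. Its components are admissible. The lines that carry the sides of the rectangles form a grid. The centers of the bounded cells of this grid that are not contained in $K$ form a set of poles for each component, and we always use these poles.

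Let a parameter $t$ decrease from a large value. Each $I^k$ evolves as follows. Its rightmost interval is at rest until $t$ reaches its midpoint. It then moves to the left, with midpoint $t$, until it touches the next interval. The two merge into one interval, whose midpoint is less than $t$, and the rule is applied again. We denote the resulting sets by $K_t$ and $U_t$.

The total length of each $I^k$ is preserved. For $t$ negative enough, each non-empty $I^k$ has become one interval centered at $t$. Then $U_t$ is a translate of a fixed staircase $U^*$, whose rectangles are centered on the axis $x=0$ and whose components are simply connected.

At any time, all midpoints are at most $t$. So if $z\in U_t\cap\{x>t\}$, the segment $[z,\sigma_tz]$ lies in $U_t$. It follows that \emph{every component of $U_t$ is $t$-polarized}. We call $t$ \emph{exceptional} if an interval starts or stops moving at time $t$, or if a moving vertical side of a rectangle meets a vertical side at rest. There are finitely many exceptional times.

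\step{2}{Monotonicity of the energy} We claim that $f(t):=\Lambda(U_t)$ is non-decreasing in $t$. This relies on three facts.

(a) \emph{The function $f$ is lower semicontinuous.} Let $K_t^\delta=K_t+(-\delta,\delta)^2$ with $\delta$ small. If $|s-t|<\delta$, then $U_s\subset K_t^\delta$. By Proposition~\ref{Prop:Main} and Lemma~\ref{Lem:Kinetic}, applied to the components of $K_t^\delta$, we have $f(s)\ge\Lambda(K_t^\delta)$. By Appendix~\ref{Sec:Outer}, $\liminf_{\delta\to0}\Lambda(K_t^\delta)\ge f(t)$.

(b) \emph{For every $t$, $\limsup_{s\nearrow t}f(s)\le f(t)$.} Indeed, for $s<t$ close to $t$, the set $U_s$ contains any given compact subset of $U_t$, and the poles of $U_t$ lie outside $K_s$.

(c) \emph{If $t$ is not exceptional, then $f(t-\eps)\le f(t)+o(\eps)$ as $\eps\searrow0$.} To see this, let $\omega$ be a component of $U_t$ with $\Lambda(\omega)=f(t)$, and let $(\psi,A)$ be a minimizer on $\omega$. Choose $\chi\in C_c^\infty(\R^2)$ equal to $1$ near the moving vertical sides and to $0$ near those at rest. Set $\xi=(-\chi,0)$. For $\eps$ small, $\mathrm{id}+\eps\,\xi$ maps $U_t$ onto $U_{t-\eps}$, and $A$ is smooth on $U_{t-\eps}$. With the notation of Appendix~\ref{Sec:Hadamard},
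\[
f(t-\eps)\le f(t)+\eps\,J(\xi)+o(\eps)\,.
\]
Let $Z$ be the set of the corners of all rectangles of $K_t$, and let $\zeta_r(z)=\prod_{q\in Z}\zeta(|z-q|/r)$. Here $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,+\infty)$. By~\eqref{Jbound} and~\eqref{Corner}, $J\big((1-\zeta_r)\,\xi\big)=O(r^{1/5})$.

Write the moving rectangles of $\omega$ as $[t-l_k,t+l_k]\times[y_{k-1},y_k]$. For $r$ small, $\zeta_r$ takes the same values on the two vertical sides of each of them. Formula~\eqref{Hadamard} gives
\[
J(\zeta_r\,\xi)=\sum_k\int_{y_{k-1}}^{y_k}\zeta_r(t+l_k,y)\,\Big(|\partial_1\psi(t+l_k,y)|^2-|\partial_1\psi(t-l_k,y)|^2\Big)\,dy\,.
\]
By~\eqref{Reflection}, $|\psi(t+s,y)|\le|\psi(t-s,y)|$ for $0<s<l_k$, and both sides vanish at $s=l_k$. So the integrand is non-positive. Letting $r\to0$, we get $J(\xi)\le0$, which proves (c).

Now let $t_1<t_2$, with no exceptional time in $(t_1,t_2]$, and let $\delta>0$. The set of $t\in[t_1,t_2]$ such that $f(t)\le f(t_2)+\delta\,(t_2-t)$ contains $t_2$ and is closed by~(a). By~(c), its least element is $t_1$. Hence $f(t_1)\le f(t_2)$. By~(b), this remains true if $t_2$ is exceptional, and the claim follows. In particular,
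\begin{equation}\label{Stair}
\lambda_B(U^*)\le\Lambda(U_t)\le\Lambda(U)\quad\forall\,t\in\R\,.
\end{equation}

\step{3}{The inequality} Let $v\in C_c^\infty(\Omega)\setminus\{0\}$. Using the squares of a fine grid, we find a staircase with $\operatorname{supp}v\subset U\subset K\subset\Omega$. Then $U^*\subset\Omega^\#$, and~\eqref{Stair} gives
\[
\frac{\int_\Omega|\nA v|^2}{\int_\Omega|v|^2}\ge\Lambda(U)\ge\lambda_B(U^*)\ge\lambda_B(\Omega^\#)\,.
\]

\step{4}{The equality case} Let $\Omega$ be given by~\eqref{Graph}, with $m$ non-constant. It is simply connected, so we can take $A=A_0$. Assume for contradiction that $\lambda_B(\Omega)=\lambda_B(\Omega^\#)$. After a translation, $m$ takes both signs. Let $\sigma=\sigma_0$, and let $\Omega_0$ be defined by~\eqref{Graph} with $m$ replaced by $\min\{m,0\}$. This domain is simply connected and $0$-polarized.

Every compact subset of $\Omega$ lies in a staircase $U\Subset\Omega$ for which each $I^k$ is a single interval. At time $t=0$, an interval $[a,b]$ of length $2\,l$ has become $[\min\{a,-l\},\min\{b,l\}]$. This operation preserves inclusions, so $U_0\subset\Omega_0$. By Lemma~\ref{Lem:Kinetic} and~\eqref{Stair}, $\lambda_B(\Omega_0)\le\Lambda(U_0)\le\lambda_B(U)$. Therefore
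\[
\lambda_B(\Omega_0)\le\lambda_B(\Omega)=\lambda_B(\Omega^\#)\,.
\]

Let $\psi$ be the ground state of $\Omega_0$. Let $Y\Subset(y_-,y_+)$ be an open interval such that $m>0$ and $\ell$ is smooth near $\overline Y$. Take $\xi=(-\varphi(y),0)$ near $\overline{\Omega_0}$, with $0\le\varphi\in C_c^\infty(Y)$. The domain $(\mathrm{id}+\eps\,\xi)(\Omega_0)$ has symmetrization $\Omega^\#$. Step~3,~\eqref{Expansion} and~\eqref{Hadamard} thus give
\[
0\le J(\xi)=\int_Y\varphi(y)\,\Big(|\partial_\nu\psi(\ell(y),y)|^2-|\partial_\nu\psi(-\ell(y),y)|^2\Big)\,dy\,.
\]
The integrand is non-positive by~\eqref{Reflection}, so it vanishes for every $\varphi$.

Let $\Gamma=\{(\ell(y),y):y\in Y\}$ and $\check\psi:=\overline{\psi\circ\sigma}$. In the gauge $A_0$, the function $\check\psi$ solves the same equation as $\psi$. Its density is $\check\rho=\rho\circ\sigma$ and its stream function is $\check\eta=\eta\circ\sigma$. We have just shown that $|\partial_\nu\check\psi|=|\partial_\nu\psi|$ on $\Gamma$, and this quantity is not zero by Lemma~\ref{Lem:Positive}~(i). It remains to compare the phases.

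Near $\Gamma$, the functions $\psi/d$ and $\check\psi/d$ are smooth and do not vanish. So we can write $\psi=u\,e^{iS}$ and $\check\psi=\check u\,e^{i\check S}$, with moduli and phases smooth up to $\Gamma$. The equation $-\Delta u+|\nabla S-A_0|^2\,u=\Lambda\,u$ shows that $\Delta u=0$ on $\Gamma$, and the same holds for $\check u$. Thus $\check u-u$, its gradient and its Laplacian vanish on $\Gamma$. It follows that $\check u-u=O(d^3)$ and $\check\rho-\rho=O(d^4)$.

By~\eqref{Reflection}, $\check\eta-\eta=O(d^4)$. This function is smooth up to $\Gamma$, so its gradient is $O(d^3)$. By Lemma~\ref{Lem:Stream}, this means that
\[
\check\rho\,(\nabla\check S-A_0)-\rho\,(\nabla S-A_0)=O(d^3)\,.
\]
Dividing by $\rho\ge2\,c\,d^2$, we find that $\nabla\check S=\nabla S$ on $\Gamma$. Hence $\check\psi$ and $e^{i\gamma}\psi$ have the same Cauchy data on $\Gamma$ for some constant $\gamma$. By Holmgren's theorem they coincide near $\Gamma$. By analyticity, $\rho=\rho\circ\sigma$ on the component $V$ of $\Omega_0\cap\sigma\Omega_0$ that contains $\Omega_0\cap(\R\times Y)$.

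Consider the maximal interval containing $Y$ on which $m\ge0$. One of its endpoints lies in $(y_-,y_+)$. Close to that endpoint there is a height $y$ such that $-\ell(y)<m(y)<0$ and the segment $[0,m(y)+\ell(y))\times\{y\}$ lies in $V$. Its endpoint $z=(m(y)+\ell(y),y)$ belongs to $\partial\Omega_0$, whereas $\sigma z\in\Omega_0$. By continuity, $\rho(\sigma z)=\rho(z)=0$. This contradicts Theorem~\ref{Thm:PF} and completes the proof of Theorem~\ref{Thm:Steiner}.\qed

\begin{remark}
Even if $U$ is simply connected, the domains $U_t$ may acquire holes when two intervals merge. This is why we work with $\Lambda$ rather than with $\lambda_B$: the optimization over the fluxes keeps $h_\pm$ equal to $0$ on the boundaries of the new holes. Equality in Theorem~\ref{Thm:Steiner} is characterized here only for the domains~\eqref{Graph}.
\end{remark}

\subsection{Polygons}\label{Sec:Polygons}

Corollary~\ref{Cor:Polygons} follows from Theorem~\ref{Thm:Steiner} by the geometric constructions of~\cite{PS}. Fix the area. The eigenvalue $\lambda_B$ is continuous under affine deformations. By the diamagnetic inequality, it is at least $\pi^2/w^2$ on a domain of width $w$. Hence it has a minimum among triangles, and a minimum among rectangles.

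If one side of a triangle is horizontal, its symmetrization is a triangle of the same area. By the equality case of Theorem~\ref{Thm:Steiner}, a minimizing triangle is symmetric about the perpendicular bisector of each side. So it is equilateral.

A quadrilateral $Q$ has an interior diagonal, and it has the form~\eqref{Graph} when this diagonal is horizontal. Its symmetrization is a kite. Sliding the chords parallel to the axis of the kite gives a rhombus. Sliding the chords parallel to a side of the rhombus gives a rectangle $Q'$. By Theorem~\ref{Thm:Steiner}, $\lambda_B(Q')\le\lambda_B(Q)$. Equality forces each of the three operations to be a translation, in which case $Q$ is both a rhombus and a rectangle, that is, a square. Applied to a minimizing rectangle, this shows that it is the square. Applied to any other quadrilateral, it gives the strict inequality.

Finally, let $P$ be a non-regular triangle or quadrilateral. The regular polygon with the same number of sides and the same perimeter contains a copy of the regular one with the same area as $P$. Since $\lambda_B$ is non-increasing under inclusion, the statements at fixed perimeter follow.\qed

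\appendix
\section{Appendix}\label{Sec:Appendix}

\subsection{First variation with respect to the domain}\label{Sec:Hadamard}

Let $(\psi,A)$ be a minimizer on an admissible domain $\Omega$, let $\xi\in C_c^\infty(\R^2,\R^2)$, and set $\Phi_\eps=\mathrm{id}+\eps\,\xi$ and $\psi_\eps=\psi\circ\Phi_\eps^{-1}$. The function
\[
F(\eps):=\int_{\Phi_\eps(\Omega)}\Big(|\nA\psi_\eps|^2-\Lambda\,|\psi_\eps|^2\Big)=\int_\Omega\Big(\big|(D\Phi_\eps)^{-T}\nabla\psi-i\,(A\circ\Phi_\eps)\,\psi\big|^2-\Lambda\,|\psi|^2\Big)\det D\Phi_\eps
\]
is smooth near $0$, and $F(0)=0$. With $J(\xi):=F'(0)$, we obtain
\begin{equation}\label{Expansion}
\lambda\big(\Phi_\eps(\Omega),A\big)\le\Lambda+\eps\,J(\xi)+o(\eps)\,.
\end{equation}
The second expression of $F$ shows that $J$ is linear and that
\begin{equation}\label{Jbound}
|J(\xi)|\le C\int_\Omega\big(|\xi|+|D\xi|\big)\big(|\nabla\psi|^2+|\psi|^2\big)\,.
\end{equation}
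Assume that $\partial\Omega$ is smooth near the support of $\xi$. We can then differentiate the first expression, with $\partial_\eps\psi_\eps=-\,\xi\cdot\nabla\psi$ at $\eps=0$. The motion of the boundary contributes $\int_{\partial\Omega}|\partial_\nu\psi|^2\,\xi\cdot\nu$. After an integration by parts, the variation of $\psi_\eps$ contributes $-2$ times the same quantity. This is Hadamard's formula
\begin{equation}\label{Hadamard}
J(\xi)=-\int_{\partial\Omega}|\partial_\nu\psi|^2\;\xi\cdot\nu\,.
\end{equation}

\subsection{Energy near a corner}

Let $(\psi,A)$ be a minimizer on a component $\omega$ of a staircase, with $\psi$ extended by $0$. For any $q\in\R^2$,
\begin{equation}\label{Corner}
\int_{|z-q|<r}\big(|\nabla\psi|^2+|\psi|^2\big)=O\big(r^{6/5}\big)\quad\mbox{as }r\to0\,.
\end{equation}
This is clear unless $q\in\partial\omega$. In that case $\omega$ avoids, near $q$, one of the four quadrants with vertex $q$. In suitable polar coordinates $(s,\theta)$ centered at $q$, it is therefore locally contained in the sector $|\theta|<3\pi/4$. On this sector, the function $b=s^{3/5}\cos(5\,\theta/8)$ satisfies
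\[
b\ge c\,s^{3/5}\,,\qquad-\,\Delta b=\Big(\frac{25}{64}-\frac9{25}\Big)\frac b{s^2}\ge c>0\quad\mbox{for }s\le1\,.
\]
Since $|\psi|$ is bounded and $-\Delta|\psi|\le\Lambda\,|\psi|$, the weak maximum principle gives $|\psi|\le C\,b$ near $q$. Caccioppoli's inequality then yields~\eqref{Corner}.

\subsection{Outer approximation of a staircase}\label{Sec:Outer}

Let $U=\operatorname{int}K$ be a staircase and $K^\delta=K+(-\delta,\delta)^2$. We prove that $\liminf_{\delta\to0}\Lambda(K^\delta)\ge\Lambda(U)$.

For $\delta$ small, $K^\delta$ is a staircase. Any point outside $K^\delta$ can be joined, within its cell of the grid of $K$ and outside $K^\delta$, to the center of this cell or to infinity. So the poles of $U$ form a set of poles for each component of $K^\delta$.

Let $(\psi_\delta,A_{\alpha_\delta})$ realize $\Lambda(K^\delta)$, and take a sequence $\delta\to0$ that achieves the lower limit. Along a subsequence, $\alpha_\delta\to\alpha$ and $\psi_\delta\to\psi$ weakly in $H^1(\R^2)$ and strongly in $L^2(\R^2)$. The limit vanishes almost everywhere outside $K$. Apart from finitely many corners, which have zero capacity, $\partial U$ consists of segments with the complement of $K$ on one side. Hence $\psi\in H^1_0(U)$, and
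\[
\Lambda(U)\le\int_U|\nabla_{\!A_\alpha}\psi|^2\le\liminf_{\delta\to0}\Lambda(K^\delta)\,.
\]

\end{document}
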